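\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Blow-up rates of equivariant wave maps in $H^s$]{Characterization of the blow-up rates of equivariant wave maps in Sobolev spaces}
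\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $1$-equivariant wave maps $\R^{1+2}\to\Sp^2$ which blow up at a finite time $T$. C\^ote, Kenig, Lawrie and Schlag showed that in degree one, below three times the energy of the harmonic map $Q$, such a solution is asymptotically a fixed map plus a copy of $Q$ at a scale $\la(t)=o(T-t)$. We classify this scale for solutions of regularity $H^s$, for every non-integer $s>1$. Put $\tau=T-t$. Either $\la\sim 2e^{-1}\tau e^{-\sqrt{|\log\tau|}}$, or $\la\sim c\,\tau^\ell|\log\tau|^{-\ell/(\ell-1)}$ for an integer $2\le\ell<s$, or $\tau^{-s}\la\log(\tau/\la)\in L^2(d\tau/\tau)$. For $s>2$ no restriction on the degree or the energy is needed.

The integral condition is sharp: every sufficiently regular rate which satisfies it is attained by an $H^s$ solution. We also construct $C^\infty$ solutions with $\la\sim e^{-1/\tau}$.
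\end{abstract}

\maketitle

\section{Introduction}

A map $U:\R^{1+2}\to\Sp^2\subset\R^3$ is a wave map if it is formally critical for the action $\int(|\nabla U|^2-|\p_tU|^2)\,dx\,dt$, that is, if
\[
\p_t^2U-\De U=(|\nabla U|^2-|\p_tU|^2)U .
\]
The flow conserves $\int(|\p_tU|^2+|\nabla U|^2)\,dx$. This energy is unchanged by the scaling $U(t,x)\mapsto U(t/\la,x/\la)$, so the problem is energy critical.

\subsection{Equivariant wave maps}
For maps of the form $U=(\sin\psi\cos\om,\sin\psi\sin\om,\cos\psi)$, with $\psi=\psi(t,r)$ and $(r,\om)$ polar coordinates, the equation and the energy become
\begin{equation}\label{wm}
\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{\sin2\psi}{2r^2}=0,\qquad
\E(\vec\psi)=\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{\sin^2\psi}{r^2}\Big)r\,dr,
\end{equation}
where $\vec\psi=(\psi,\psi_t)$. The Cauchy problem is locally well posed for finite energy data \cite{STZ2}. We say that $\psi$ has degree one if $\psi(t,0)=0$ and $\psi(t,\infty)=\pi$. The energy minimizers in this class are the harmonic maps $Q_\la(r)=2\arctan(r/\la)$, and we write $Q=Q_1$. We also set $\|f\|_H^2=\int(f_r^2+r^{-2}f^2)\,r\,dr$.

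Struwe \cite{St} proved that a singularity can form only through the concentration of a harmonic map. C\^ote, Kenig, Lawrie and Schlag \cite[Theorem 1.3]{CKLS} showed that a smooth degree one solution with $\E(\vec\psi)<3\E(Q)$ which blows up at time $T$ satisfies
\begin{equation}\label{ckls}
\vec\psi(t)=\vec\varphi+(Q_{\la(t)},0)+o_{H\times L^2}(1),\qquad \la(t)=o(T-t),
\end{equation}
with $\vec\varphi$ independent of time. They left the rate $\la(t)$ undetermined. After the sequential results of C\^ote \cite{Co} and of Jia and Kenig \cite{JK}, the decomposition was extended to all energies by Duyckaerts, Kenig, Martel and Merle and by Jendrej and Lawrie.

\begin{thm}[{\cite[Theorem 3]{DKMM}, \cite[Theorem 1]{JL}}]\label{res}
Let $\psi$ be a finite energy solution of \eqref{wm} with maximal time of existence $T<\infty$. There are $J\ge1$, signs $\iota_j$, continuous functions $\la_j(t)>0$ and a finite energy pair $\vec\varphi$ such that, with $\la_{J+1}(t)=T-t$,
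\[
\Big\|\vec\psi(t)-\vec\varphi-\sum_{j=1}^J\iota_j(Q_{\la_j(t)},0)\Big\|_{H\times L^2}+\sum_{j=1}^J\frac{\la_j(t)}{\la_{j+1}(t)}\to0\quad\text{as }t\to T .
\]
\end{thm}

In degree one with $\E(\vec\psi)<3\E(Q)$ there is only enough energy for $J=1$.

What is known about the rate comes from particular families of solutions. Krieger, Schlag and Tataru \cite{KST} and Gao and Krieger \cite{GK} obtained $\la=(T-t)^p$ for every $p>1$, with solutions of finite regularity across the light cone. Rapha\"el and Rodnianski \cite{RR} found a stable regime which contains smooth solutions; see also the formal analysis in \cite{OS}. Its exact rate, \eqref{rate1} below, was established by Kim \cite{Kim}. Jeong \cite{Je} and Li, Yi and Zhao \cite{LYZ} constructed smooth solutions with the quantized rates \eqref{rate2}. In the converse direction, Jendrej, Lawrie and Rodriguez \cite{JLR} determined the rate when the radiation $\vec\varphi$ has a prescribed power behavior at the origin.

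These examples suggest that the regularity of a solution decides which rates are available to it. We prove this, with no assumption on the radiation and no closeness to a known regime.

\subsection{Classification of the blow-up rates}
We call a finite energy solution on $[0,T)$ an \emph{$H^s$ solution} if $\vec\psi$ is continuous in time with values in $H^s_\loc\times H^{s-1}_\loc((0,\infty))$. This holds in particular if $(U,\p_tU)$ is continuous in $H^s_\loc\times H^{s-1}_\loc(\R^2)$.

\begin{thm}[Classification of blow-up rates in $H^s$]\label{main}
Let $s>1$, $s\notin\Z$, and let $\psi$ be an $H^s$ solution of \eqref{wm} which blows up at time $T$. If $s<2$, assume that $J=1$ in Theorem~\ref{res}, as is the case in degree one with $\E(\vec\psi)<3\E(Q)$. Then $J=1$, and as $\tau=T-t\to0$ the scale $\la=\la_1$ satisfies exactly one of the following.
\begin{itemize}
\item[(i)] The rate is the stable one:
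\begin{equation}\label{rate1}
\la(t)=(2e^{-1}+o(1))\,\tau\, e^{-\sqrt{|\log\tau|}} .
\end{equation}
\item[(ii)] There are an integer $\ell$ with $2\le\ell<s$ and a constant $c_0>0$ such that
\begin{equation}\label{rate2}
\la(t)=(c_0+o(1))\,\frac{\tau^\ell}{|\log\tau|^{\ell/(\ell-1)}} .
\end{equation}
\item[(iii)] We have $\la\log(\tau/\la)=o(\tau^s)$ and
\begin{equation}\label{rate3}
\int_0\Big(\frac{\la\log(\tau/\la)}{\tau^s}\Big)^2\,\frac{d\tau}{\tau}<\infty .
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Any regularity above the energy class thus improves the bound $\la=o(T-t)$ in \eqref{ckls} to $\la\le(2e^{-1}+o(1))\tau e^{-\sqrt{|\log\tau|}}$, and this bound is attained. A solution which does not attain it is faster by a power of $\tau$.
\end{rem}

\begin{rem}
For an integer $s\ge2$ one applies the theorem with a slightly smaller exponent, and (iii) becomes $\la=O(\tau^{s-\de})$ for all $\de>0$. We do not determine the logarithmic endpoint in that case. Nor do we treat solutions with $J\ge2$ when $s\le2$.
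\end{rem}

\subsection{Sharpness of the classification}
In case (iii) there is no further quantization, and \eqref{rate3} cannot be strengthened.

\begin{thm}[Blow-up at a prescribed rate]\label{exist}
Let $\La_0(\tau)$ be positive for small $\tau>0$, and assume one of the following:
\begin{itemize}
\item[(a)] $\La_0$ is holomorphic in a truncated sector around the positive axis, and $\tau\La_0'/\La_0\to p>1$ as $\tau\to0$ in this sector;
\item[(b)] $\La_0(\tau)=e^{-1/\tau}$.
\end{itemize}
Then there is a degree one solution, with energy arbitrarily close to $\E(Q)$, which blows up at a time $T$ with $\la(t)=(1+o(1))\La_0(T-t)$. It is smooth near $r=0$, and it is an $H^s$ solution for every $s>1$ for which \eqref{rate3} holds.
\end{thm}

For example, let $p>1$ be a non-integer. The rate $\tau^p|\log\tau|^q$ is attained by an $H^s$ solution with one bubble if and only if $s<p$, or $s=p$ and $q<-\frac32$. In particular the limited regularity of the solutions in \cite{KST,GK} is forced by their rates. Letting $s\to\infty$ we obtain the following statement.

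\begin{cor}
A smooth finite energy solution which blows up in finite time has $J=1$, and its scale satisfies \eqref{rate1}, or \eqref{rate2} for some $\ell\ge2$, or $\la=O(\tau^n)$ for all $n$. Each of these cases occurs, by \cite{RR,Kim}, by \cite{Je,LYZ}, and by Theorem~\ref{exist}(b) respectively.
\end{cor}

\subsection{Remarks on the proofs of the main results}
We rescale the solution in a backward light cone and divide by the size of its deviation from a harmonic map. The wave outside the bubble converges to a polynomial free wave, with trace $a(t)$ on the axis. The normalized scale converges to a function $y\ge0$ with $y''=a$ on $\{y>0\}$. The main point is to show that $y$ can neither hit zero with nonzero speed before the blow-up time nor rest at zero while $a\neq0$. Once this is known, $\la$ either has an integer order of vanishing or is controlled by the frequency envelope of the data. In the first case a nonlocal equation for $\la$ gives the logarithmic corrections.

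\subsubsection*{Results and ideas used in the proofs}
\begin{itemize}
\item Apart from the local theory, the only result on wave maps on which Theorems~\ref{main} and~\ref{exist} depend is Theorem~\ref{res}.
\item We use null coordinates and virial identities as in \cite{CTZ,STZ1}, the Bogomolny factorization as in \cite{RS,RR}, and frequency envelopes as in \cite{Tao}.
\item The compactness scheme follows Simon's proof of the Schauder estimates \cite{Si}. Lemma~\ref{rest} is modeled on nondegeneracy in the obstacle problem \cite{Caf}.
\item Nonlocal equations for the scale appear in \cite{BHK,DPW} for the heat flow and in Pillai's construction \cite{Pi} of global wave maps.
\item For Theorem~\ref{exist} we solve \eqref{wm} outward from the axis, using Nagumo's norms as in \cite{Wa}.
\end{itemize}

\subsection{Structure of the paper}
Section~\ref{s2} collects the basic identities. Section~\ref{s3} treats the wave outside the bubble and Section~\ref{s4} the motion of the bubble. In Section~\ref{s5} we classify the limits and obtain the alternative between an integer exponent and \eqref{rate3}. Section~\ref{s6} completes the proof of Theorem~\ref{main}. Theorem~\ref{exist} is proved in Section~\ref{s7}.

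\subsection{Notation and conventions}
Spatial $L^2$ norms are taken with respect to $r\,dr$. Implicit constants may depend on $s$ and on the solution, and $X\simeq Y$ means $X\lesssim Y\lesssim X$. We fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and put $\chi_R=\chi(\cdot/R)$. We pass to subsequences freely and often omit the index $n$.

\section{Preliminaries}\label{s2}

\subsection{Properties of blow-up solutions}
Until the end of Section~\ref{s6}, $\psi$ is as in Theorem~\ref{main}. Using the symmetries we arrange that $T=0$, $\psi(t,0)=0$ and $\iota_1=1$. We also rescale so that the properties below, which hold for $t$ near $0$, hold on $[-2,0)$. The function $\psi$ is bounded, and by Theorem~\ref{res}
\begin{equation}\label{cone}
\Big\|\vec\psi(t)-\sum_j\iota_j(Q_{\la_j(t)},0)\Big\|_{H\times L^2(r\le|t|)}\to0 .
\end{equation}
Choose $\zeta\in C_c^\infty((Q(\frac12),Q(2)))$ with $\zeta\ge0$ and $\int\zeta(Q(r))\,dr=1$, and define
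\[
\la(t)=\int_0^{4\la_1(t)}\zeta(\psi(t,r))\,dr .
\]
The integrand is supported in $[\la_1/3,3\la_1]$. Hence $\la\in C^1$, $\la'=\int_0^{4\la_1}\zeta'(\psi)\psi_t\,dr$ and $\la/\la_1\to1$. It suffices to prove Theorem~\ref{main} for this $\la$. We set
\[
v=\psi_t,\quad w=\psi_r-\frac{\sin\psi}{r},\quad g=\pi-\psi,\quad h=\psi-Q_\la,\quad c=\cos\psi .
\]

\begin{lem}\label{static}
We have $|\la'|\lesssim\|v\|_{L^2(r\le4\la)}$. If $R\ge4\la$, then $\|h\|_{L^\infty(r\le R)}\lesssim\|w\|_{L^2(r\le R)}$. If the right-hand side is small, it also bounds $\|h/r\|_{L^2(r\le R)}$.
\end{lem}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality. Since $h$ is bounded, we may assume that $\de=\|w\|_{L^2(r\le R)}$ is small. Choose $r_*=(1+o(1))\la_1$ with $\psi(r_*)=\pi/2$, and let $x=\log(r/r_*)$ and $h_*=\psi-Q_{r_*}$. Then
\[
\p_xh_*+h_*\tanh x=rw+O(h_*^2),\qquad h_*|_{x=0}=0 .
\]
The solution operator has kernel $\cosh x'/\cosh x\le2e^{-|x-x'|}$, with $x'$ between $0$ and $x$. A continuity argument gives $\|h_*\|_{L^2\cap L^\infty(dx)}\lesssim\de$ on $r\le R$. The definition of $\la$ then gives $\la/r_*=1+O(\de)$.
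\end{proof}

\subsection{The first order system}
Equation \eqref{wm} implies
\begin{equation}\label{dirac}
v_t=w_r+\frac{1+c}{r}w,\qquad w_t=v_r-\frac crv .
\end{equation}
From \eqref{dirac} and $w=h_r-ch/r+O(h^2/r)$ we obtain
\begin{align}
\p_t\big(r(v^2+w^2)\big)&=\p_r(2rvw),\label{id0}\\
\p_t(r^2vw)&=\tfrac12\p_r\big(r^2(v^2+w^2)\big)-r\big((1+c)v^2-cw^2\big),\label{id1}\\
\p_t(r^2vw+rv\sin\psi)&=\p_r\big(\tfrac12r^2(v^2+w^2)+rw\sin\psi\big)-rv^2,\label{id2}\\
\p_t(rhv)&=\p_r(rhw)+r(v^2-w^2)-rv\,\p_tQ_\la+O(h^2|w|).\label{id3}
\end{align}
We use these only in integrated form. In that form they pass from smooth to finite energy solutions by continuous dependence, and there are no boundary terms at $r=0$.

Two second order forms of the equation will also be needed. The functions $G=\sqrt r\,g$ on $\{r>0\}$ and $u=g/r$ on $\R^{1+4}$ satisfy
\begin{align}
G_{tt}-G_{rr}&=r^{-3/2}f(g),& f(g)&=g/4-\sin g\cos g,\label{1d}\\
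u_{tt}-\De_{\R^4}u&=r^{-3}S(g),& S(g)&=g-\sin g\cos g .\label{4d}
\end{align}
Equation \eqref{4d} holds in distributions across the axis, since $-\De_{\R^4}r^{-1}=r^{-3}$.

\subsection{Quantities on backward cones}
Fix a \emph{vertex} $t_0\in[-\frac18,0]$. Let $Z(m)=m\log(2+1/m)$. This function is increasing, and $Z(Cm)\le CZ(m)$ for $C\ge1$. For $0<\rho\le1$ put
\[
D(\rho)=\|(v,w)(t_0-\rho)\|_{L^2(r\le\rho)},\quad m(\rho)=\frac{\la(t_0-\rho)}{\rho},\quad M(\rho)=D(\rho)+Z(m(\rho)).
\]
By \eqref{id0}, $D$ is nondecreasing, and $D(\rho)^2$ bounds the integral of $r(v-w)^2$ along any incoming ray in the cone after time $t_0-\rho$. Since $\la$ is Lipschitz, $M(\rho)\le1$ implies $M(\rho')\lesssim1$ for $\rho'\ge\rho$. By Lemma~\ref{static}, at time $t_0-\rho$,
\begin{equation}\label{pw}
|h|\lesssim M(\rho),\qquad |g|\lesssim\min(1,\la/r)+M(\rho)\qquad(r\le\rho).
\end{equation}
Now $S(g)=S(\pi-Q_\la)+O(|h|\sin^2Q_\la+|h|^3)$ and $\int_0^\infty S(\pi-Q_\la)\,dr=4\la$. So at the same time, if $M(\rho)\lesssim1$,
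\begin{equation}\label{source}
\Big|\int_0^\rho S(g)\phi\,dr-4\la\phi(0)\Big|\lesssim\rho M(\rho)^2\big(\|\phi\|_\infty+\rho\|\phi'\|_\infty\big)
\end{equation}
for every Lipschitz $\phi$. Thus the bubble acts in \eqref{4d} as a point source.

\section{The incoming wave}\label{s3}

\subsection{The frequency envelope}
Let $\ka=\frac14\operatorname{dist}(s,\Z)$. Choose
\[
s-1<\ga'<\ga<s-\tfrac12-\ka,\qquad\sigma:=\ga-\tfrac12>0,
\]
with $\ga,\ga',\sigma\notin\Z$. The regularity of $\psi$ enters only through two functions.

The first is the restriction $F(x)$ of $G$ to the ray $t-r=-1$, parametrized by $x=t+r$. By d'Alembert's formula for \eqref{1d}, $F$ is of class $H^s$ near $[-\frac34,0]$.

For the second, let $E=-(4\pi^2)^{-1}(t^2-r^2)_+^{-3/2}1_{t>0}$ be the forward fundamental solution in $\R^{1+4}$. Let $\theta(t)$ be smooth, with $\theta=0$ for $t\le-\frac12$ and $\theta=1$ for $t\ge-\frac14$. Then
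\begin{equation}\label{duh}
\theta u=u_{\rm in}+E*(\theta r^{-3}S(g)),\qquad u_{\rm in}=E*(2\theta'u_t+\theta''u).
\end{equation}
The kernel $E$ is smooth inside the cone. So near the segment $[-\frac18,0]\times\{0\}$ the function $u_{\rm in}$ is the sum of a smooth free wave and a free wave with data in $H^s\times H^{s-1}(\R^4)$. Let $\PP_{t_0}$ be its Taylor polynomial of degree $\lfloor s\rfloor-2$ at $(t_0,0)$, with $\PP_{t_0}=0$ if $s<2$. It is a free wave.

\begin{lem}\label{env}
There is a positive function $\e(\rho)=o(\rho^{s-1})$ such that
\begin{equation}\label{eps}
\int_0^1\frac{\e(\rho)^2}{\rho^{2(s-1)}}\frac{d\rho}\rho<\infty,\qquad
\min_\pm x^{s-1\pm\ka}\le\frac{\e(x\rho)}{\e(\rho)}\le\max_\pm x^{s-1\pm\ka},
\end{equation}
and such that the following hold uniformly in the vertex.
\begin{itemize}
\item[(a)] For $\rho\le1+t_0$, the function $\rho^{-1/2}F(t_0-\rho\,\cdot)$ is within $O(\e(\rho))$, in $C^\ga\cap H^1([0,\frac12])$, of a polynomial of degree at most $s$.
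\item[(b)] As $\rho\to0$, $\rho\,(u_{\rm in}-\PP_{t_0})(t_0+\rho t,\rho r)=O(\e(\rho))$ in $L^2_\loc(\R^{1+4})$.
\end{itemize}
\end{lem}

\begin{proof}
Cut off $F$, and decompose it and the $H^s$ wave into Littlewood--Paley pieces at dyadic frequencies $\om\ge1$. Their $L^2$ norms are at most $c_\om\om^{-s}$, with $(c_\om)\in\ell^2$ and $c_1\ge1$. Put
\[
\e(\rho)=\rho^{s-1}\sum_\om c_\om\min\big(\rho\om,(\rho\om)^{-1}\big)^\ka .
\]
This satisfies \eqref{eps}. For $\om\le1/\rho$ we use Bernstein's inequality and Taylor's formula. The remainders are $O(\rho^{s-1}c_\om(\rho\om)^j)$, with $j=\lfloor s\rfloor+\frac32-s$ in (a) and $j=\lfloor s\rfloor+1-s$ in (b). For $\om>1/\rho$ we estimate the pieces, and in (b) also their Taylor polynomials, directly. We get the same bound with $j=\max(\ga+\frac12-s,1-s)$ in (a) and $j=\lfloor s\rfloor-s$ in (b). In each case $|j|\ge\ka$. The smooth part of $u_{\rm in}$ contributes $O(\rho^{\lfloor s\rfloor})$.
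\end{proof}

The size of the solution at the scale $\rho$ and at all earlier scales is measured by
\[
N(\rho)=\e(\rho)+\sup_{\rho\le\rho'\le1}(\rho/\rho')^{s-\frac12}M(\rho').
\]
Note that $N(\rho')\le(\rho'/\rho)^{s-\frac12}N(\rho)$ for $\rho'\ge\rho$.

\subsection{Regularity across the cone}
We use the null coordinates $\xi=t_0-t+r$ and $\eta=t_0-t-r$. Outgoing waves may be very rough, but regularity in $\eta$ survives.

\begin{lem}\label{conormal}
Let $N(\rho)\le1$ and $\rho\le\xi\le1+t_0$. On $[0,\frac12]$ we have $\|g(\xi,\xi\,\cdot)\|_{C^\ga}\lesssim N(\xi)$. Moreover $\xi^{-1/2}G(\xi,\xi\,\cdot)$ is the sum of a term which is $O(N(\xi))$ in $C^{1+\ga'}$ and a term which is $O(\e(\xi))$ in $H^1$.
\end{lem}

\begin{proof}
Let $X_\al(\xi)=\|g(\xi,\xi\,\cdot)\|_{C^\al([0,1/2])}$. On this segment $r\ge\xi/4$ and $t_0-t\in[\xi/2,\xi]$. If $M(\xi)$ is small, Lemma~\ref{static} gives $\la\lesssim\xi M(\xi)$ and $|h|\lesssim D(\xi)$ there. Hence $X_0(\xi)\lesssim M(\xi)$ in all cases. By \eqref{1d},
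\begin{equation}\label{ray}
\p_\eta G(\xi,\eta)=\p_\eta\big[F(t_0-\eta)\big]-\frac14\int_\xi^{1+t_0}\big(r^{-3/2}f(g)\big)(\xi',\eta)\,d\xi' .
\end{equation}
Since $g$ is bounded, Moser's inequality bounds the H\"older seminorm of order $\ga'$ of the integrand by $C\xi'^{-3/2-\ga'}X_{\ga'}(\xi')$. So $\xi^{-1/2}G(\xi,\xi\,\cdot)$ is the sum of a polynomial of bounded degree, the remainder in Lemma~\ref{env}(a), and a term whose $C^{1+\ga'}$ norm is at most a constant times
\[
Y(\xi)=\int_\xi^{1+t_0}(\xi/\xi')^{\ga'+\frac12}X_{\ga'}(\xi')\,\frac{d\xi'}{\xi'} .
\]
The polynomial is then $O(X_0+\e+Y)$, and so $X_\ga\lesssim N+Y$. As $\ga'>s-1$, we have $\sup Y/N\lesssim\sup X_{\ga'}/N$, with suprema over $[\rho,1+t_0]$. These suprema are finite because $\psi$ is an $H^s$ solution. The inequality $X_{\ga'}\le\de X_\ga+C_\de X_0$ with $\de$ small finishes the proof.
\end{proof}

A radial free wave in $\R^{1+4}$ is determined by its trace $a$ on an interval of the axis. In the double cone over that interval it equals
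\[
u[a](t,r)=\frac2\pi\int_{-1}^1a(t+rx)\sqrt{1-x^2}\,dx .
\]
For $t<t_0$ write $\theta=\sum\theta_\vr$, by means of a smooth partition of unity indexed by dyadic $\vr$, with $\theta_\vr$ supported in $\vr\le t_0-t\le4\vr$. Let $u_\vr=E*(\theta_\vr r^{-3}S(g))$, and let $\bar m(\vr)$ be the supremum of $m$ on $[\vr,4\vr]\cap(0,1]$.

\begin{lem}\label{trace}
Let $N(\rho)\le1$ and $\vr\ge\rho$. In the double cone over $[t_0-\vr/4,t_0]$ we have $u_\vr=u[a_\vr]$, where
\[
a_\vr(t)=-2\int\frac{\theta_\vr(t')\la(t')}{(t-t')^3}\,dt'+\tilde a_\vr(t),\qquad
\|\tilde a_\vr(t_0+\vr\,\cdot)\|_{C^\sigma([-1/4,0])}\lesssim\frac{N(\vr)^2}\vr .
\]
The same norm of $a_\vr$ is $O\big((\bar m(\vr)+N(\vr)^2)/\vr\big)$.
\end{lem}

\begin{proof}
With $x=t_0-t\in[0,\vr/4]$, the trace of $u_\vr$ is the finite part integral
\[
a_\vr(t)=-\frac12\iint(\xi-x)^{-3/2}(\eta-x)_+^{-3/2}\,\theta_\vr S(g)\,dr\,dt' .
\]
This formula and the identity $u_\vr=u[a_\vr]$ are justified by mollifying in time. Split the integral smoothly into the regions $\eta\ge\xi/3$ and $\eta\le\xi/2$. In the first, $\eta\ge\vr/2$, the kernel is smooth at scale $\vr$, and \eqref{source} gives the main term and an admissible error. In the second, $S(g)$ is $O(N(\vr)^3)$ in the scaled $C^\ga_\eta$ norm by Lemma~\ref{conormal}. The integral in $\eta$ is a derivative of order $\frac12$, which maps $C^\ga$ to $C^\sigma$.
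\end{proof}

\subsection{Extraction of a polynomial wave}
Consider vertices $t_n\to0$, scales $\rho_n\to0$ and numbers $\nu_n\to0$. We call $(t_n,\rho_n,\nu_n)$ \emph{admissible beyond} $\rho_*\ge0$ if
\[
\e(\rho_n)=o(\nu_n),\qquad N(\rho\rho_n)=O(\nu_n)\quad\text{for each }\rho>\rho_*,
\]
where $N$ refers to the vertex $t_n$. For $\rho_*=0$ we just say \emph{admissible}.

Given such a sequence we always work with the rescaled solutions $\psi(t_n+\rho_nt,\rho_nr)$. We keep the same letters for all rescaled quantities and write $\nu=\nu_n$ and $L=|\log\nu|$. Since $Z(m)\lesssim\nu$, we have $\la\lesssim\nu/L$ locally on $t<-\rho_*$. Let
\[
a^K=\PP_{t_n}|_{r=0}+\sum_{\vr\ge K}a_\vr .
\]

For a polynomial $a(t)=\sum a_jt^j$ of degree at most $s$, put
\[
v_a=-r\p_tu[a],\quad w_a=-r^{-1}\p_r(r^2u[a]),\quad D_a(\rho)=\|(v_a,w_a)(-\rho)\|_{L^2(r\le\rho)} .
\]
Then $w_a(t,0)=-2a(t)$ and $D_a$ is nondecreasing. So $D_a(1)$ is a norm, and by scaling
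\begin{equation}\label{Da}
D_a(\rho)\simeq\sum_j|a_j|\rho^{j+1}.
\end{equation}

\begin{prop}\label{limit}
Let a sequence be admissible beyond $\rho_*$. Along a subsequence there is a polynomial $a$ of degree at most $s$ such that:
\begin{itemize}
\item[(a)] $a^K/\nu\to a$ uniformly on $[-K/4,0]$, for each large $K$;
\item[(b)] $(v,w)/\nu\to(v_a,w_a)$ in $L^2(r\,dr\,dt)$ on compact subsets of $\Gamma=\{t<-\rho_*,\ 0\le r\le|t|\}$;
\item[(c)] $D(\rho)/\nu\to D_a(\rho)$ locally uniformly on $\rho>\rho_*$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the weak limit.} By \eqref{source}, the source of $\sum_{\vr<K}u_\vr$ is $o(\nu)$ in $L^1$ on compact subsets of $\Gamma$. So this sum is $o(\nu)$ in distributions in the interior of the cone. By Lemma~\ref{trace}, the H\"older seminorm of order $\sigma$ of $\sum_{\vr\ge K}a_\vr$ is at most
\[
C\sum_{\vr\ge K}\vr^{-1-\sigma}\big(\bar m(\vr)+N(\vr)^2\big).
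\]
Each term is $o(\nu)$ and is $O(\nu\vr^{s-3/2-\sigma})$. Since $\sigma>s-\frac32$, the sum is $o(\nu)$. Thus $a^K/\nu$ is uniformly within $o(1)$ of a polynomial of degree at most $s$. By \eqref{duh} and Lemma~\ref{env}(b), $u=u[a^K]+o(\nu)$ in distributions, in the part of $\Gamma$ inside the double cone over $[-K/4,0]$. By \eqref{pw}, $u/\nu$ is bounded in $L^1_\loc$, so the polynomials are bounded. This gives (a), and weak convergence in (b).

\emph{Step 2: no energy is trapped on the axis.} We may assume that the measures $\nu^{-2}(v^2+w^2)r\,dr\,dt$ converge weakly. Fix a cutoff $\phi(t)\ge0$, and write
\[
[\![q]\!]=\limsup_{R\to0}\,\limsup_{n\to\infty}\ \nu^{-2}\Big|\iint\phi\chi_R\,q\,r\,dr\,dt\Big| .
\]
The limiting measure of $\operatorname{supp}\phi\times[R/2,R]$ tends to $0$ with $R$. Also $|\sin\psi|\lesssim\nu$ on this set for large $n$, and
\[
\|\sin\psi\|_{L^2(r\le R)}\lesssim\la|\log\la|^{1/2}+R\nu\le o(\nu)+R\nu .
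\]
Testing \eqref{id2} with $\phi\chi_R$ therefore gives $[\![v^2]\!]=0$. Then \eqref{id1} gives $[\![cw^2]\!]=0$.

Next let $\chi^\de\ge0$ have compact support, equal $1$ on $[0,2]$, and satisfy $|x\p_x\chi^\de|\le\de$. Testing \eqref{id3} with $\phi\chi^\de(r/\la)$ and using Lemma~\ref{static}, we get
\[
\iint_{r\le2\la}\phi\,w^2r\,dr\,dt\le C_\de\iint_{r\le C_\de\la}\phi\,v^2r\,dr\,dt+C\de\nu^2+o(\nu^2).
\]
So the left side is $o(\nu^2)$. Since $c\le-\frac12$ for $r\ge2\la$, we have $w^2\le-2cw^2+3w^21_{r\le2\la}$. Hence $[\![w^2]\!]=0$.

\emph{Step 3: strong convergence.} Away from the axis $g/\nu$ is bounded in $H^1_\loc$, and so precompact in $L^2_\loc$. By Lemma~\ref{conormal}, $\p_\eta G(\xi_1,\cdot)/\nu$ is precompact in $L^2([0,\xi_1/2])$ for each large fixed $\xi_1$. Integrating \eqref{1d} along incoming rays from $\xi=\xi_1$, we see that
\[
(v+w)/\nu=(2\p_\eta g-r^{-1}\sin g)/\nu
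\]
converges strongly on compact subsets of $\Gamma\cap\{r>0\}$.

Let $\mu$ be the weak limit of $|(v,w)/\nu-(v_a,w_a)|^2r\,dr\,dt$. It gives no mass to the axis, by Step 2. It gives none to $r=|t|$, by the convergence of $v+w$ and the bound for $v-w$ on incoming rays. Since $2vw=(v+w)^2-(v^2+w^2)$, identity \eqref{id0} gives $\int(\Phi_t+\Phi_r)\,d\mu=0$ for all $\Phi$ which are smooth up to $r=0$ and compactly supported in $\Gamma\cap\{r<|t|\}$. Take $\Phi(t,r)=\int_0^\infty\Phi_0(t+x,r+x)\,dx$, with $\Phi_0$ supported in the interior of $\Gamma$. We get $\int\Phi_0\,d\mu=0$. Thus $\mu=0$, which is (b). Finally (c) follows from (b) because $D$ is monotone and $D_a$ is continuous.
\end{proof}

\section{The motion of the bubble}\label{s4}

In this section we consider a sequence of rescalings of $\psi$, numbers $\nu\to0$ with $L=|\log\nu|$, and intervals $I=I_n$ contained in a fixed compact interval $I_0$. We assume that, for a fixed $r_0>0$,
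\begin{equation}\label{regime}
\|(v,w)(t)\|_{L^2(r\le r_0)}\lesssim\nu\ \text{ in a fixed neighborhood of }I_0,\qquad \la\simeq\bar\la:=\nu/L\ \text{ on }I .
\end{equation}

\subsection{Decay of the error near the axis}
The next lemma says that near the axis the solution moves along the family $Q_\la$, up to a small error.

\begin{lem}\label{led}
Let $R_0=L^{-240}$. Then
\[
\int_I\big\|(v+\la'\la^{-1}\sin Q_\la,\ w)\big\|^2_{L^2(r\le R_0)}\,dt\lesssim L^{-18}\nu^2 .
\]
Moreover $\|\la'+\be\|_{L^2(I)}\lesssim L^{-10}\nu$ for a function $\be$ with $\|\be\|_{L^2(\R)}\lesssim\nu$ and Fourier support in $[-L^{180},L^{180}]$.
\end{lem}

\begin{proof}
Put $\de=L^{-60}$ and $\om=\de^{-3}$, so that $R_0=\de^4$. In this proof $\|\cdot\|$ is the norm of $L^2(dt)$. Since $|\la'|\lesssim\nu$, we have $\la\simeq\bar\la$ in the $L^{-2}$-neighborhood of $I$. Take cutoffs $\phi_1,\phi_2$ supported there, with $\phi_2=1$ on $I$, $\phi_1=1$ on $\operatorname{supp}\phi_2$ and $|\phi_i'|\lesssim L^2$.

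We regard \eqref{dirac} as an evolution in $r$ for $(V,W)=r(v,w)$:
\begin{equation}\label{side}
V_r=W_t+(1+c)V/r,\qquad W_r=V_t-cW/r .
\end{equation}
For a solution, $\frac12\p_r\|(V,W)\|^2=r^{-1}\int((1+c)V^2-cW^2)\,dt$, and $c\le0$ for $r\ge C\bar\la$. So a solution of \eqref{side} with an added source $\mathcal F$ satisfies
\begin{equation}\label{inward}
\|(V,W)(r)\|\lesssim\max(1,\bar\la/r)\Big(\|(V,W)(r')\|+\int_r^{r'}\|\mathcal F\|\Big),\qquad r<r' .
\end{equation}

\emph{Step 1: $R_0\le r\le\de$.} Here $1+c=O(\nu^2/r^2)$. So $\phi_1(V,W)$ solves \eqref{side} with $c=-1$ and a source satisfying $\int\|\mathcal F\|\,dr\lesssim L^2\de\nu$. Choose $r_2\in[\de/2,\de]$ at which $\|\phi_1(V,W)\|\lesssim\nu$. By \eqref{inward} this bound holds on $[R_0,r_2]$. Split $\phi_1(V,W)$ into the parts $(V^+,W^+)$ and $(V^-,W^-)$ with time frequencies above and below $\om$.

For $r\ge1/\om$, the quantity
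\[
\mathcal H=r^{-1}\|(V^+,W^+)\|^2-r^{-2}\langle\p_t^{-1}V^+,W^+\rangle
\]
is comparable to its first term. Up to source terms, $\mathcal H'=r^{-3}\langle\p_t^{-1}V^+,W^+\rangle=O(\mathcal H/(\om r^2))$. Gronwall's inequality gives
\[
\|(V^+,W^+)(1/\om)\|\lesssim(\om\de)^{-1/2}\nu+L^2\de\nu\lesssim L^2\de\nu,
\]
and \eqref{inward} carries this bound to $R_0$. For the low frequencies, $\p_r(W^-/r)=V_t^-/r$ up to the source. Hence
\[
\|W^-(R_0)\|\lesssim\big(R_0/\de+R_0\om|\log\de|+L^2\de\big)\nu\lesssim L^2\de\nu .
\]
With $\be=\frac12V^-(R_0)$ we have shown that $\|\phi_1(V,W)(R_0)-(2\be,0)\|\lesssim L^2\de\nu$.

\emph{Step 2: $r\le R_0$.} Let $\Theta=r^2/(r^2+\la^2)$. Then $2\Theta=r\la^{-1}\sin Q_\la$ and $r\Theta_r=(1+\cos Q_\la)\Theta$. The pair $\phi_2(V-2\be\Theta,W)$ solves \eqref{side} with source terms coming from $\phi_2'$, from $\p_t(\be\Theta)$, and from $\be(c-\cos Q_\la)\Theta/r$. Their norms have integral $O(R_0(L^2+\om)\nu+L\nu^2)$ over $(0,R_0)$. By \eqref{inward},
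\begin{equation}\label{step2}
\|\phi_2(V-2\be\Theta,W)(r)\|\lesssim L^2\de\nu\max(1,\bar\la/r).
\end{equation}

\emph{Step 3: $r\le r_1:=\de^{1/2}\bar\la$.} Add $\frac32$ times \eqref{id3} to \eqref{id1}. The quadratic bulk term is $-r((c-\frac12)v^2+(\frac32-c)w^2)$, and $c\ge\frac34$ for $r\le2r_1$. We test with $\phi_2^2\chi_{2r_1}$. By \eqref{step2}, $\|\phi_2(V,W)\|\lesssim L^2\de^{1/2}\nu$ for $r\simeq r_1$, so the flux terms are $O(L^2\de^{1/2}\nu^2)$. The term with $\p_tQ_\la$ is $O(\de\nu^2)$, and the others are $O(L^2\nu^3)$. Thus
\[
\int_I\|(v,w)\|^2_{L^2(r\le r_1)}\,dt\lesssim L^2\de^{1/2}\nu^2 .
\]
Together with \eqref{step2} for $r\ge r_1$, this gives
\[
\int_I\|(v-\be\la^{-1}\sin Q_\la,w)\|^2_{L^2(r\le R_0)}\,dt\lesssim L^{-28}\nu^2 .
\]
Insert this in the formula for $\la'$. Since $\int\zeta'(Q)\sin Q\,dr=-1$, we obtain the bound for $\la'+\be$. The first claim follows because $\|\la^{-1}\sin Q_\la\|^2_{L^2(r\le1)}\lesssim L$.
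\end{proof}

\subsection{The modulation equations}
For $\nu^{1/2}\le R\le r_0$ define
\[
b_R=\int\Theta\,v\,\chi_R\,dr,\qquad\log\bar R=-\int\chi_R'\log r\,dr .
\]

\begin{lem}\label{modul}
We have
\begin{align}
b_R'&=\frac{\la'^2}{\la}-\int w\chi_R'\,dr+O_{L^1(I)}(L^{-8}\nu),\label{b'}\\
b_R&=-2\la'\Big(\log\frac{\bar R}{\la}-\frac12\Big)+O_{L^2(I)}(L^{-8}\nu)\qquad\text{if }R\le R_0 .\label{b}
\end{align}
\end{lem}

\begin{proof}
By \eqref{dirac} and the equation for $\Theta$,
\[
b_R'=\int\Theta_tv\chi_R\,dr-\int\Theta w\chi_R'\,dr+\int\Theta(c-\cos Q_\la)w\chi_R\,\frac{dr}r .
\]
By Lemma~\ref{static} the last term is $O(L\|w\|_{L^2(r\le R_0)}+\nu^2/R_0)$. In the second term we may replace $\Theta$ by $1$, at a cost $O(\nu^{3/2})$. In the first, $\|\Theta_t/r\|_{L^2}\lesssim|\la'|/\la\lesssim L$, and the region $r\ge\min(R/2,R_0)$ contributes $O(\nu^2)$. By Lemma~\ref{led} we may thus replace $v$ by $-2\la'r/(r^2+\la^2)$. This gives
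\[
4\la\la'^2\int_0^\infty\frac{r^3\,dr}{(r^2+\la^2)^3}=\frac{\la'^2}{\la}.
\]
The same replacement in $b_R$ gives \eqref{b}, since $\|\Theta\chi_R/r\|_{L^2}^2\lesssim L$.
\end{proof}

\begin{prop}\label{ode}
Assume \eqref{regime} and that $w/\nu\rightharpoonup w_a$ for a polynomial $a$. Let $y_n=L\la/\nu$. Then there are solutions $Y_n$ of $Y''=a$ with $\sup_{I_n}|y_n-Y_n|\to0$. If $|I_n|\gtrsim1$, then also $\|y_n'\|^2_{L^2(I_n)}\lesssim\log L$.
\end{prop}

\begin{proof}
Fix a small $R>0$ and let $B=-b_R/(2\nu)$, so that $|B|\lesssim\sqrt L$. By Cauchy--Schwarz, $b_R-b_{R_0}=O(\nu\sqrt{\log L})$. Up to $O(\nu^2)$ this difference is also the time derivative of $-\int g(\chi_R-\chi_{R_0})\,dr$, a quantity of size $O(\la\log L+R\nu)$. The main term in \eqref{b} is the derivative of $-2\la\log(\bar R_0/\la)-\la=-2\nu(y_n+o(1))$. Hence on $I$
\begin{gather}
|y_n'|\lesssim|B|+\sqrt{\log L}+o_{L^2}(1),\qquad y_n(t)-y_n(t')=\int_{t'}^tB+O(R)+o(1),\label{yB}\\
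B'=-\frac{y_n'^2}{2Ly_n}+\frac1{2\nu}\int w\chi_R'\,dr+o_{L^1}(1).\label{B'}
\end{gather}
It follows that the oscillation of $B$ on $I$ is $O_R(|I|)+o(1)$. If $|I|\to0$, then $y_n$ is within $O(R)+o(1)$ of an affine function, which suffices. If $|I|\gtrsim1$, then $B$ is bounded because $y_n$ is. So $\|y_n'\|_{L^2}^2\lesssim\log L$, and the first term in \eqref{B'} tends to $0$ in $L^1$. The primitive of the second converges uniformly to that of $a+O(R)$. Now let $R\to0$.
\end{proof}

\begin{cor}\label{pair}
Along a subsequence of any admissible sequence, $y_n=L\la/\nu$ converges locally uniformly on $(-\infty,0)$ to a continuous $y\ge0$ with $y''=a$ on $\{y>0\}$. Moreover, locally uniformly,
\[
M(\rho)/\nu\to M_\infty(\rho):=D_a(\rho)+y(-\rho)/\rho .
\]
\end{cor}

\begin{proof}
The $y_n$ are locally bounded. If they are not asymptotically equicontinuous, then for some $\de>0$ they vary by $\de$ on intervals of length $o(1)$ on which $y_n\ge\de$. Extend these to maximal intervals, within a larger compact set, on which $y_n\ge\de/2$. The functions $Y_n$ of Proposition~\ref{ode} then have unbounded slopes. Following them in the direction of increase contradicts the bound on $y_n$. So a subsequence converges, and Proposition~\ref{ode} gives the equation. Finally $Z(m(\rho))/\nu=y_n(-\rho)/\rho+o(1)$.
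\end{proof}

We call $(a,y)$ a \emph{limit pair}. If the vertex of an admissible sequence is moved to rescaled times $t_n'\to t'<0$, the sequence remains admissible, and the limit pair is translated by $t'$.

\section{Rigidity}\label{s5}

\subsection{The zero set of a limit}
Corollary~\ref{pair} says nothing about the set $\{y=0\}$. There we must pass to smaller scales.

\begin{lem}\label{impact}
For a limit pair there is no $t_*<0$ such that $y>0$ just to the left of $t_*$, $y(t_*)=0$ and $y'(t_*-)<0$.
\end{lem}

\begin{proof}
We work in the rescaled variables.

\emph{Step 1.} Consider new vertices in a compact subset of $(-\infty,0)$, and numbers $\De,\nu'\to0$ such that
\begin{equation}\label{slow}
\nu\lesssim\De^{-\ka}\nu',\qquad Z(m(\rho))\lesssim(\rho/\De)^\ka\nu'\quad\text{for }\De\le\rho\le1 .
\end{equation}
We claim that $D(\De)=o(\nu')$. If not, let $\rho'$ maximize $\rho^{-2\ka}D(\rho)$ on $[\De,1]$, and put $\nu''=D(\rho')$. Then $(\rho'/\De)^{2\ka}\nu'\lesssim\nu''\lesssim\nu$, so $\rho'\to0$ and $\nu\lesssim\rho'^{-2\ka}\nu''$. Also $M(\rho)\lesssim(\rho/\rho')^{2\ka}\nu''$ on $[\rho',1]$. By \eqref{eps} and $3\ka<s-1$, we have $\e(\rho')=o(\nu'')$. So the scales $\rho'$ and sizes $\nu''$ are admissible beyond $1$. Their polynomial $\tilde a$ satisfies $D_{\tilde a}(\rho)\le\rho^{2\ka}$ for $\rho>1$, and hence vanishes by \eqref{Da}. This contradicts $D(2\rho')\ge\nu''$.

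\emph{Step 2.} Suppose that $t_*$ exists, and fix $t_1<t_*$ with $y$ decreasing on $[t_1,t_*]$. Let $T_k$ be the first time after $t_1$ at which $y_n=2^{-k}$, and let $\De_k=T_{k+1}-T_k$. Call $k$ \emph{good} if $T_{k+2}$ exists and
\[
y_n\le2^{1-k}\ \text{ on }[T_k,T_{k+2}],\qquad|\log_2(2\De_{k+1}/\De_k)|<\ka/2 .
\]
If $k_0$ is large, each fixed $k\ge k_0$ is good for large $n$. As long as the indices are good, $\De_k$ decreases geometrically and $T_k<t_*/2$. Since $\la$ is positive before the vertex, there is a first bad index $j=j_n\ge k_0$, and $j_n\to\infty$.

Put $\be_k=\la(T_k)/\De_k$ and $\nu'=Z(\be_j)$. Since $|\la'|\lesssim\nu$, we have $\nu'\to0$. For $k_0\le k\le j$, goodness gives
\[
\be_k\le2^{\ka(j-k)/2}\be_j\le(\De_k/\De_j)^\ka\be_j .
\]
Take the vertex $T_j+4\De_j$ and $\De=8\De_j$. If $\rho\ge\De$ and $T_j+4\De_j-\rho\in[T_k,T_{k+1}]$, then $\rho\gtrsim\De_k$ and $m(\rho)\lesssim\be_k$. Times before $T_{k_0}$ correspond to $\rho\gtrsim1$, and $\be_{k_0}\simeq\nu/L$. Hence \eqref{slow} holds, and $D(8\De_j)=o(\nu')$.

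Now rescale by $\De_j$ and apply Proposition~\ref{ode} with size $\nu'$ and $a=0$. We use the maximal subinterval of $[T_{j-1},T_j+3\De_j]$ which starts at $T_{j-1}$ and on which $\frac18\le\la/\la(T_j)\le8$. It contains $[T_j,T_{j+1}]$ because $j-1$ is good. So on it
\[
\frac{\la(t)}{\la(T_j)}=1-\frac{t-T_j}{2\De_j}+o(1),
\]
and it ends only when this ratio reaches $\frac18$. Thus $j$ is good, a contradiction.
\end{proof}

\begin{lem}\label{rest}
Let $s>2$, and let $(a,y)$ be a limit pair with $a\not\equiv0$. Then $y$ does not vanish on any interval.
\end{lem}

\begin{proof}
Suppose that $y=0$ and $a\ne0$ on $I_*=[t_*-\de,t_*+\de]\subset(-\infty,0)$. Then $\la^*=\max_{I_*}\la=o(\nu/L)$. Let $t'$ maximize $\la(t)^{1/3}-2(\la^*)^{1/3}|t-t_*|/\de$ on $I_*$, and put $\la_0=\la(t')$. Then $|t'-t_*|<\de/2$ and
\begin{equation}\label{pick}
\la(t)^{1/3}\le\la_0^{1/3}+C(\la^*)^{1/3}|t-t'|\quad\text{on }I_* .
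\end{equation}
We may assume that $a(t')\to a_0\ne0$. Define $R$ by $Z(\la_0/R)=\nu R$. Then $R\to0$ and $\la_0=(1+o(1))\nu R^2/|\log\nu R|$. Therefore
\[
\la_0/R^2=o(\nu),\qquad\la^*R^3=o(\la_0).
\]
Fix $K_0>\sqrt{2/|a_0|}$ and move the vertex to $t'+K_0R$. By \eqref{pick}, $m(\rho)\lesssim\la_0/\rho+\rho^2\nu/L$ for $R\le\rho\lesssim1$. So in this range
\begin{equation}\label{msum}
Z(m(\rho))\lesssim\nu\rho,\qquad\sum_{R\le\vr\lesssim1}\bar m(\vr)/\vr=o(\nu).
\end{equation}
Also $\e(\rho)=o(\nu\rho)$ for $\rho\le1$, because $s-1-\ka>1$.

Let $\rho'\in[R,1]$ tend to $0$, and suppose that $D(\rho)\lesssim\nu\rho$ on $[\rho',1]$. Then $N(\rho)\lesssim\nu\rho$ there, and the scales $\rho'$ with sizes $\nu\rho'$ are admissible beyond $1$. By Lemma~\ref{trace} and \eqref{msum}, $a^{K\rho'}-a^K=o(\nu)$ within distance $K\rho'/4$ of the vertex. By Proposition~\ref{limit}(a), applied at both scales, the polynomial of the new sequence is the constant $a_0$. In particular $D(2\rho')/(\nu\rho')\to2\sqrt2\,|a_0|$.

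This shows that $D(\rho)\le C_1\nu\rho$ on all of $[R,1]$ if $C_1$ is large. Indeed, otherwise let $\rho'$ be the largest scale at which equality holds. Then $\rho'\to0$ by Proposition~\ref{limit}(c), and $D(\rho')\le D(2\rho')$ gives $C_1\le2\sqrt2\,|a_0|$.

We may therefore take $\rho'=R$. By \eqref{pick} and the monotonicity of $D$, this sequence is admissible, and its limit pair $(a_0,\tilde y)$ satisfies $\tilde y\le1=\tilde y(-K_0)$. If $a_0>0$, this contradicts $\tilde y''=a_0$. If $a_0<0$, then $\tilde y$ reaches zero with negative slope at the time $-K_0+\sqrt{2/|a_0|}<0$. This contradicts Lemma~\ref{impact}.
\end{proof}

\begin{cor}\label{one}
If $s>2$, then $J=1$.
\end{cor}

\begin{proof}
Suppose that $J\ge2$. Take vertices $t_n\nearrow0$ and put $\mu_n=\la_2(t_n)$. By \eqref{cone}, $\psi_t\to0$ in $L^2(r\le|t|)$. So $\psi(t_n+\mu_nt,\mu_n\cdot)-\psi(t_n,\mu_n\cdot)\to0$ in $L^2_\loc$ for $-1\le t\le0$, and by continuity $\la_2(t_n+\mu_nt)/\mu_n\to1$ uniformly. Using \eqref{cone} again we find, locally uniformly in $\rho\in(0,1]$,
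\[
m(\rho\mu_n)\to0,\qquad D(\rho\mu_n)\to\|2Q'\|_{L^2(r\le\rho)}\simeq\rho .
\]
If $\nu_n\to0$ slowly enough, $(t_n,\nu_n\mu_n,\nu_n)$ is thus admissible, with $y\equiv0$ and $a\not\equiv0$. This contradicts Lemma~\ref{rest}.
\end{proof}

\begin{lem}\label{liouville}
Let $-1<\al_-<\al_+$ be non-integers. Let $(a,y)$ be a limit pair with $M_\infty(\rho)\le\max_\pm\rho^{\al_\pm}$ for all $\rho>0$.
\begin{itemize}
\item[(a)] If $[\al_-,\al_+]$ contains no integer, then $a=0$ and $y=0$.
\item[(b)] If it contains exactly one integer $\ell-1$, and $\ell<s$, then $y=c_0|t|^\ell$ and $a=y''$ for some $c_0\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{Da}, either $a=0$, or we are in case (b) with $\ell\ge2$ and $a=a_0|t|^{\ell-2}$, $a_0\ne0$. In the second situation $s>2$ and $\al_->0$. In both, $y\le|t|^{1+\al_-}$ near $0$.

Suppose that $a_0<0$. By Lemma~\ref{rest} the set $\{y>0\}$ has a component. On it $y$ is concave, so $y$ vanishes with negative slope at its right endpoint. This endpoint is not negative by Lemma~\ref{impact}, and it is not $0$ because $\al_->0$.

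Hence $a\ge0$, and $y$ is convex and nonincreasing. If $y\equiv0$, then $a=0$ by Lemma~\ref{rest}. Otherwise $\{y>0\}=(-\infty,t_*)$, and $t_*=0$ by Lemma~\ref{impact} if $a=0$ and by Lemma~\ref{rest} if $a\ne0$. So $y''=a$ on $(-\infty,0)$ and $y(0)=0$. The bound near $0$ excludes a linear term in $y$ unless $\al_-<0$. In that case the bound at infinity excludes it unless $\ell=1$.
\end{proof}

\subsection{Quantization of the exponent}
From now on the vertex is $0$. Since $J=1$, \eqref{cone} gives $M(\rho)\to0$.

\begin{prop}\label{quant}
One of the following holds.
\begin{itemize}
\item[(a)] $M(\rho)\lesssim\e(\rho)$.
\item[(b)] There is an integer $1\le\ell<s$ such that $\la(\rho t)/\la(-\rho)\to|t|^\ell$ as $\rho\to0$, locally uniformly in $t<0$. Moreover $(0,\rho_n,Z(m(\rho_n)))$ is admissible for every $\rho_n\to0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\al_*=\sup\{\al\ge0:M(\rho)=O(\rho^\al)\}$. For $-1<\al_-<\al_*$ and $\al_-<\al_+\le s-\frac12$, with $\al_+>0$, define
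\[
M^*(\rho)=\max_{0<\rho'\le1}M(\rho')\min_\pm(\rho/\rho')^{\al_\pm}.
\]
The maximum is attained, and $M^*(\rho)\to0$ as $\rho\to0$. A maximizer $\rho'$ satisfies $M(\rho')=M^*(\rho')$. If $\rho_n\to0$ and $\e(\rho_n)=o(M^*(\rho_n))$, then $(0,\rho_n,M^*(\rho_n))$ is admissible and $M_\infty(\rho)\le\max_\pm\rho^{\al_\pm}$. If the $\rho_n$ are maximizers, then also $M_\infty(1)=1$.

\emph{Case 1: $\al_*\ge s-1$.} Take $\al_\pm=s-1\pm\ka$. By \eqref{eps}, a maximizer $\rho'$ for $\rho$ satisfies $M(\rho')/\e(\rho')\ge M(\rho)/\e(\rho)$. So if (a) fails, there are maximizers $\rho_n\to0$ with $\e(\rho_n)=o(M(\rho_n))$. This contradicts Lemma~\ref{liouville}(a).

\emph{Case 2: $\al_*<s-1$.} Take non-integers $\al_-<\al_*<\al_+<s-1$ such that $[\al_-,\al_+]$ contains no integer except possibly $\al_*$. The function $\rho^{-\al_+}M^*(\rho)$ is monotone and unbounded, so it tends to infinity. Hence $\e=o(M^*)$, and a maximizer $\rho'$ for $\rho$ tends to $0$ with $\rho$. Applying Lemma~\ref{liouville} along maximizers, we see that $\al_*=\ell-1$ is an integer and that $M(x\rho')/M(\rho')\to x^{\al_*}$ for each $x>0$.

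If $\rho'\ge2\rho$, replacing $\rho'$ by $\rho'/2$ would multiply the maximized quantity by $2^{\al_+-\al_*}+o(1)>1$. If $\rho'\le\rho/2$, replacing $\rho'$ by $2\rho'$ would multiply it by $2^{\al_*-\al_-}+o(1)>1$. So $\rho'\simeq\rho$, and the limit pair along any sequence $\rho_n\to0$ is nonzero. By Lemma~\ref{liouville}(b) it has $y=c_0|t|^\ell$ with $c_0>0$. Thus $M^*\simeq Z(m)$, and (b) holds.
\end{proof}

By Lemma~\ref{env}, alternative (a) implies case (iii) of Theorem~\ref{main}.

\section{Universality of the blow-up rates}\label{s6}

We now assume Proposition~\ref{quant}(b). When we rescale by $\rho$, we write $m=m(\rho)$, $\nu=Z(m)$ and $L=|\log\nu|$. Then $\nu\simeq mL$ and $N(\rho)\simeq\nu=\rho^{\ell-1+o(1)}$. Condition \eqref{regime} holds on every compact interval $I\subset(-\infty,0)$, and by Proposition~\ref{ode}
\begin{equation}\label{h1}
\|\la'\|_{L^2(I)}\lesssim m\sqrt{\log L}.
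\end{equation}

\subsection{The equation for the scale}
Define
\[
\LL q(t)=\p_t\int_0^\infty q(t-x)\log x\,dx .
\]
The expression $\la\log(2/\la)+\LL\la$ transforms like $\la$ under rescaling.

\begin{prop}\label{effective}
There are $\ka_0>0$ and a polynomial $\mathfrak p$ of degree at most $\ell-2$, with $\mathfrak p=0$ if $\ell=1$, such that the distribution
\[
\RR=\p_t^2\Big[\la\log\frac2\la+\frac\la2+\LL(\theta\la)\Big]+\frac{\la'^2}{2\la}-\mathfrak p
\]
satisfies, after rescaling by a small $\rho$,
\[
|\langle\RR,\phi\rangle|\lesssim L^{-7}m\|\phi\|_{H^1}+m^{1+\ka_0}\|\phi\|_{C^4},\qquad\phi\in C_c^\infty(I).
\]
\end{prop}

\begin{proof}
Fix a large $K$. Let $\hat\la=\la\sum_{\vr<K}\theta_\vr$, and let $\hat u=E*(8\pi^2\hat\la(t)\de_{x=0})$ be the field of the corresponding point source. Let $\Phi$ be a radial test function supported over $I$ near the axis. The backward solution of the wave equation with source $\Phi$ is $O(\|\Phi\|_{C^4})$ in $C^1$ for bounded times. By \eqref{duh}, \eqref{source} and Lemma~\ref{env}(b),
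\begin{equation}\label{match}
|\langle u-\hat u-u[a^K],\Phi\rangle|\lesssim(\nu^2+\e(\rho))\|\Phi\|_{C^4}\lesssim\nu^{1+\ka_1}\|\Phi\|_{C^4}
\end{equation}
for some small $\ka_1>0$, because $\ell<s$.

Let $R=\nu^{\ka_1/16}$. For $r\simeq R$ we have $w=-r^{-1}\p_r(r^2u)+O(\nu^3R^{-4})$. So $\iint\phi\,w\chi_R'\,dr\,dt$ is, up to a negligible error, the pairing of $u$ with a function $\Phi$ such that $\|\Phi\|_{C^4}\lesssim R^{-8}\|\phi\|_{C^4}$. By Proposition~\ref{limit}(a), $|a^K|\lesssim\nu$. Hence $u[a^K]$ contributes $2\int a^K\phi\,dt+O(\nu R^2\|\phi\|_{C^3})$. The field $\hat u$ is explicit:
\[
\hat u=-\frac2r\p_r\Psi,\qquad-\frac1r\p_r(r^2\hat u)=2\Psi_{tt},\qquad\Psi=\int_r^\infty\frac{\hat\la(t-x)}{\sqrt{x^2-r^2}}\,dx .
\]
Integrating by parts in $x$ after pairing with $\phi''$, we may replace $\Psi$ by $\hat\la\log(2/r)+\LL\hat\la$, with an error $O(\nu R|\log R|\|\phi\|_{C^3})$. Thus, up to errors of the second type in the statement,
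\[
\int w\chi_R'\,dr=2a^K-2\p_t^2\big[\la\log(2/\bar R)+\LL\hat\la\big]\quad\text{on }I .
\]
Insert this and \eqref{b} in \eqref{b'}. The terms with $\log\bar R$ cancel. Up to admissible errors we obtain
\[
\p_t^2\Big[\la\log\frac2\la+\frac\la2+\LL\hat\la\Big]+\frac{\la'^2}{2\la}=a^K .
\]
By Lemma~\ref{trace},
\[
a^K=-\p_t^2\LL(\theta\la-\hat\la)+\PP_0|_{r=0}+\sum_{\vr\ge K}\tilde a_\vr .
\]
If $\ell=1$, the last two terms are $O(\rho+\nu^2)$, since $N(\vr)\lesssim\nu\vr^{1/4}$ for $\vr\ge1$.

If $\ell\ge2$, return to the original variables. The norm of $\tilde a_\vr$ in Lemma~\ref{trace} is $O(\vr^{\ell-5/4})$, and $\sigma>\ell-\frac32$. Let $\mathfrak p$ be the sum of the Taylor polynomials of degree $\ell-2$ at $0$ of $\PP_0|_{r=0}$ and of all the $\tilde a_\vr$. For $|t|\simeq\rho$, the last two terms differ from $\mathfrak p$ by at most a constant times
\[
\rho^{\ell-1}+\sum_{\vr\ge K\rho}\vr^{\ell-\frac54}(\rho/\vr)^{\ell-\frac32}+\sum_{\vr<K\rho}\vr^{\ell-\frac54}(\rho/\vr)^{\ell-2}\lesssim\rho^{\ell-\frac32}.
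\]
After rescaling this is $O(\rho^{\ell-1/2})$, which is $O(m^{1+\ka_0})$ for small $\ka_0$.
\end{proof}

\subsection{Reduction to a differential equation}
Put
\[
\tau=-t=e^{-x},\qquad\DD=\tau\p_\tau=-\p_x,\qquad\theta\la=\tau^\ell A(x).
\]
From now on $L=L(x)=\log(\tau/\la)=(\ell-1)x-\log A$, which is comparable to the previous $L$. By Proposition~\ref{quant}(b), $A(x+x')/A(x)\to1$ locally uniformly in $x'$. Hence $A(x+x')\lesssim e^{|x'|/4}A(x)$ for large $x$.

The operator $\mathcal Tq=\LL q-q\log\tau$ commutes with dilations. For $\al<0$, differentiating the Beta integral gives
\[
\mathcal T\tau^\al=-\big(\digamma(-\al)-\digamma(1)\big)\tau^\al,\qquad\digamma=\Gamma'/\Gamma .
\]
Fix $\phi\in C_c^\infty(\R)$ with $\phi\ge0$ and $\int\phi=1$. Let $*$ denote convolution in $x$, and let $\Pi(z)=(z+1)\cdots(z+\ell)$. Then $\tau\p_\tau^{\ell+1}(\tau^\ell A)=\DD\Pi(\DD)A$ and
\[
\phi*\big(\tau\p_\tau^{\ell+1}\mathcal T(\tau^\ell A)\big)=k*A .
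\]
Here $k$ is smooth and vanishes near $-\infty$. It is $O(e^{-x})$ together with its derivatives, because the kernel of $\p_t^{\ell+1}\LL$ is a multiple of $(t-t')^{-\ell-2}$ for $t'<t$. Taking $A=e^{-zx}$ with $z<-\ell$ and continuing analytically to $\operatorname{Re}z<1$, we see that the multiplier of $k$ is that of $\phi$ times
\[
-z\Pi(z)\big(\digamma(-\ell-z)-\digamma(1)\big)=-\Pi(z)\big(1+(1+\tfrac12+\dots+\tfrac1\ell)z+O(z^2)\big).
\]
A kernel of this type whose multiplier vanishes to order $j$ at $z=0$ is $\DD^j$ of another such kernel. We denote these kernels by $k_1,k_2$.

Apply $\tau\p_\tau^{\ell-1}$ to $\RR$, which removes $\mathfrak p$, and convolve with $\phi$. With $c_1=\log2+\frac12$, Proposition~\ref{effective} gives
\begin{equation}\label{conv}
\DD\Pi(\DD)\phi*\big(A(L+c_1)\big)+k*A+\phi*\Big(\tau\p_\tau^{\ell-1}\frac{\la'^2}{2\la}\Big)=O(L^{-7}A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main} for $\ell\ge2$]
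Write $\la'^2/(2\la)=\tau^{\ell-2}q(x)$. By \eqref{h1}, $q=O(A\log L)$ in $L^1$ on unit intervals. The third term of \eqref{conv} is $\DD(\DD+1)\cdots(\DD+\ell-2)\phi*q$, so it is $\DD$ of a function of size $O(A\log L)$. Let $\bar A=\Pi(\DD)\phi*A/\ell!=(1+o(1))A$. Since $k=-\Pi(\DD)\phi+\DD k_1$, equation \eqref{conv} takes the form
\[
X'=-(1+O(L^{-7}))\bar A,\qquad X=(L+O(\log L))\bar A .
\]
As $L=(\ell-1+o(1))x$, we first get $\log X=O(\log x)$, and hence $\log A=O(\log x)$. Then $L=(\ell-1)x+O(\log x)$, and
\[
\frac{X'}X=-\frac1{(\ell-1)x}+O\Big(\frac{\log x}{x^2}\Big).
\]
So $x^{1/(\ell-1)}X$ has a positive limit, and therefore so does $x^{\ell/(\ell-1)}A$. This is \eqref{rate2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $\ell=1$]
Now $\la'^2/(2\la)$ contributes at leading order, and we must improve \eqref{h1}. Let $\epsilon=L^{-3/4}$.

\emph{Step 1.} We claim that $\DD A=O(\epsilon A)$ in $L^2$ on unit intervals. Rescale by $\rho$. Let $q\in H_0^1(I)$, and let $\tilde q$ be its mollification at scale $L^{-200}$. We apply Proposition~\ref{effective} to $\tilde q$, and note three facts.
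\begin{itemize}
\item $\p_t^2\LL(\theta\la-\hat\la)=O(m)$ on $I$, and $\la'^2/\la=O(m\log L)$ in $L^1$.
\item On bounded intervals $\LL$ agrees with a Fourier multiplier of size $O(\log(2+|\om|))$. Composed with the mollification, it has norm $O(\log L)$ on $L^2$.
\item $\log(2/\la)=L+O(1)$ near $I$.
\end{itemize}
With \eqref{h1} these give $L\,|\int\la'\tilde q'|\lesssim m(\log L)^{3/2}\|q'\|_{L^2}$. By the second statement of Lemma~\ref{led}, $|\int\la'(q'-\tilde q')|\lesssim L^{-9}m\|q'\|_{L^2}$. So $\la'$ is within $O(\epsilon m)$ of a constant in $L^2(I)$.

In other words, $\Omega=\p_\tau\la=A+\DD A$ is within $O(\epsilon A)$ of a constant, in $L^2$, on each $x$-interval of length $2$. Since $\la$ vanishes at $\tau=0$, we have $A(x)=\int_0^\infty e^{-x'}\Omega(x+x')\,dx'$. Comparing the constants on overlapping intervals gives $\Omega-A=O(\epsilon A)$, which is the claim.

\emph{Step 2.} We have $k=-(1+2\DD)\phi+\DD^2k_2$ and
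\[
\frac{\tau\la'^2}{2\la}=\frac A2+\DD A+\frac{(\DD A)^2}{2A}.
\]
Let $\bar A=\phi*A$. By Step 1, \eqref{conv} becomes
\begin{equation}\label{X}
\DD X=\tfrac12\bar A\,(1+O(\epsilon^2)),\qquad X=(1+\DD)\phi*\big(A(L+c_1)\big)-\bar A+k_2*\DD A .
\end{equation}
Put $X_0=\phi*(A(L+c_1-1))$, so that $(1+\DD)X_0=X+O(\epsilon A)$. We invert $1+\DD$ by the integral $\int_0^\infty e^{-x'}(\cdot)(x+x')\,dx'$ and find
\[
X_0=X-(1+\DD)^{-1}\DD X+O(\epsilon A)=X-\tfrac12\bar A+O(\epsilon A).
\]
On the other hand $L=-\log A$. Expanding $A\log A$ to second order about $\bar A$ gives $X_0=\bar A(-\log\bar A+c_1-1+O(\epsilon^2))$. Hence $X=\bar A(-\log\bar A+\log2+O(\epsilon))$.

Define the large number $\tilde L$ by $X=e^{-\tilde L}(\tilde L+\log2)$. Then $e^{-\tilde L}=\bar A(1+O(\epsilon/L))$, and \eqref{X} reads
\[
\tilde L'\,(\tilde L+\log2-1)=\tfrac12+O(\tilde L^{-3/2}).
\]
Integrating, we get first $\tilde L\simeq\sqrt x$ and then $(\tilde L+\log2-1)^2=x+O(x^{1/4})$. So $L=\sqrt x+1-\log2+o(1)$. Since $\la=\tau e^{-L}$, this is \eqref{rate1}.

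The rates \eqref{rate1} and \eqref{rate2} with $\ell<s$ violate \eqref{rate3}, so the three cases exclude each other. The proof of Theorem~\ref{main} is complete.
\end{proof}

\section{Sharpness of Theorem~\ref{main}}\label{s7}

We prove Theorem~\ref{exist} by prescribing the scale on the axis and solving \eqref{wm} in the direction of increasing $r$. Again $T=0$ and $\tau=-t$.

\subsection{The solution near the axis}
For $g=2\arctan(\La/r)$, equation \eqref{wm} becomes
\begin{equation}\label{Lam}
\La_{rr}+\Big(\frac3r-\frac{4r}{r^2+\La^2}\Big)\La_r=\La_{tt}-\frac{2\La(\La_t^2-\La_r^2)}{r^2+\La^2}.
\end{equation}
Let $d(\tau)=\de\tau$ in case (a) and $d(\tau)=\de\tau^2$ in case (b), with $\de$ small. Put $b=\La_0/d$ and $L=|\log b|$.

\begin{lem}\label{inner}
There is $\de_1>0$ such that, for small $\tau$, \eqref{wm} has a smooth solution in $r\le4\de_1d(\tau)$ with $\La(t,0)=\La_0(\tau)$ and
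\[
|\p_t^j\La_r|\lesssim_jd^{-j-1}bL\,r,\qquad j\ge0 .
\]
\end{lem}

\begin{proof}
Fix a small $\tau_0$ and freeze $d,b,L$ there. Center time at $-\tau_0$, rescale $t$ and $r$ by $d$, and write $\La=\La_0(\tau_0)y$. The prescribed trace $y_0$ is holomorphic on $|t|\le2$, with $y_0=1+O(\de)$. With $\mu=r^3/(r^2+b^2)^2$, equation \eqref{Lam} reads $\mu^{-1}(\mu y_r)_r=\mathcal G$, where
\[
\mathcal G=y_{tt}-\frac{2b^2y(y_t^2-y_r^2)}{r^2+b^2y^2}+\Big(\frac{4r}{r^2+b^2y^2}-\frac{4r}{r^2+b^2}\Big)y_r .
\]
We solve for $z=y_r/r$ the fixed point problem
\[
z=\frac1{r\mu}\int_0^r\mu\,\mathcal G\,dr',\qquad y=y_0+\int_0^rr'z\,dr' .
\]
We work on the set where $\mathfrak d=1-|t|-Kr>0$, with $K$ large. The functions are holomorphic in $t$ and continuous in $r$, and the norm is $\|z\|=\sup\mathfrak d^{1/2}|z|$. Cauchy's estimates give
\[
|y-y_0|\lesssim K^{-1}r\|z\|,\qquad|\p_t^j(y-y_0)|\lesssim K^{-1}r\,\mathfrak d^{\frac12-j}\|z\|\quad(j=1,2).
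\]
On the ball $\|z\|\le C_0L$ we have $|r^2+b^2y^2|\simeq(r+b)^2$. Put $\om_1=r\mathfrak d^{-3/2}$ and $\om_2=b^2(r+b)^{-2}\mathfrak d^{-1/2}$. Then
\[
|\mathcal G|\le C\big(1+K^{-1}\|z\|\om_1+\de\|z\|\om_2\big)+C'L^3\frac{b^2r}{(r+b)^2\,\mathfrak d},
\]
where $C$ is absolute and $C'$ depends on $C_0$. The last fraction is at most $\sqrt{b\,\om_1\om_2}\le\sqrt b\,(\om_1+\om_2)$. The difference of two values of $\mathcal G$ obeys the same bound without the term $1$, with $\|z\|$ replaced by $\|z-\tilde z\|$ and $L^3$ by $L^3\|z-\tilde z\|$.

For $r'\le r$ we have $\mu(r')/\mu(r)\lesssim(r+b)/(r'+b)$. So the integral operator sends functions bounded by $1$, $\om_1$, $\om_2$ to functions of norm $O(L)$, $O(1/K)$, $O(1)$ respectively. The map is therefore a contraction if $C_0$ and $K$ are large and $\de$ and $\tau_0$ are small. The fixed point is real for real $t$ and is $O(L)$ for $|t|\le\frac12$, $r\le1/(4K)$. This gives the stated bounds.

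Near the axis, $\psi/r$ and all its time derivatives are bounded. It solves a semilinear wave equation in $\R^{1+4}$ with smooth nonlinearity, so it is smooth by elliptic regularity. Two smooth solutions with the same trace have the same Taylor series in $r$. The energy inequality in the $r$-direction loses only a power of $r$, so they coincide in the double cone over their common time interval. Hence the local solutions patch together.
\end{proof}

\subsection{Extension across the light cone}
\begin{proof}[Proof of Theorem~\ref{exist}]
Let $g_0=2\arctan(\La/r)$ be given by Lemma~\ref{inner}, and let $d_1=\de_1d(\tau)$. In case (a) put $M_0(r)=Z(\La_0(r)/r)$, which is regularly varying of index $p-1>0$. In case (b) put $M_0(r)=r^{p-1}$, with $p$ arbitrarily large. For $r\simeq d_1$, the lemma and the equation give $|\p^jg_0|\lesssim r^{-j}M_0(r)$ for all derivatives.

\emph{Step 1: existence.} We look for $g=\chi(r/2d_1)g_0+k$, with $k=0$ for $r\le d_1$. The equation for $k$ is
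\begin{equation}\label{k}
k_{rr}+\frac{k_r}r-\frac k{r^2}-k_{tt}=\mathcal F-\frac{S(g_1+k)-S(g_1)}{r^2}.
\end{equation}
Here $\mathcal F$ is the error made by the cutoff, supported in $d_1\le r\le2d_1$, and $g_1=\chi(r/2d_1)(1-\chi(2r/d_1))g_0$. Multiply $\mathcal F$ and $g_1$ by a cutoff in time which equals $1$ for small $\tau$, and extend them by zero to all $t\in\R$. Then $|\p^j(g_1,r^2\mathcal F)|\lesssim r^{-j}M_0(r)$. The supports lie in $|t|\lesssim r$ in case (a) and in $|t|\lesssim\sqrt r$ in case (b).

We solve \eqref{k} with zero data at $r=0$. By Riemann's formula, the solution operator has the kernel
\[
\frac12\sqrt{\frac{r'}r}\,P_{1/2}\Big(\frac{r^2+r'^2-(t-t')^2}{2rr'}\Big)1_{|t-t'|<r-r'} .
\]
It is bounded, because the Legendre function satisfies $P_{1/2}(x)\lesssim\sqrt x$ for $x\ge1$. Moreover $\int_0^rM_0\,dr'/r'\lesssim M_0(r)$. A contraction among functions with the above supports gives, for small $r$, a solution with $|k|\lesssim M_0(r)$. In case (b) the wider support costs a factor $r^{-1/2}$, which is harmless since $p$ is arbitrary. As $|d_1'|<1$, finite speed of propagation gives $k=0$ for $r\le d_1$. So $\psi=\pi-g$ solves \eqref{wm} for small $\tau>0$ and small $r$.

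\emph{Step 2: regularity.} The function $\tilde k=\sqrt r\,k$ solves an equation $\tilde k_{rr}-\tilde k_{tt}=\Phi$. Let $X_\al(r)=\|k(r\,\cdot,r)\|_{H^\al(\R)}$, so that $X_0\lesssim M_0$. By \eqref{k} and Moser's inequality,
\[
\|\Phi(\cdot,r)\|_{\dot H^\al(\R)}\lesssim r^{-1-\al}\big(X_\al(r)+M_0(r)\big),\qquad\al\ge0 .
\]
For $1\le\al<p$, the energy inequality gives
\[
X_\al(r)\lesssim M_0(r)+\int_0^r(r/r')^{\al-1}\big(X_{\al-1}(r')+M_0(r')\big)\frac{dr'}{r'} .
\]
By interpolation, $X_\al\lesssim M_0$. To justify the absorption, first cut off $\mathcal F$ near $r=0$ and then pass to the limit. Now take $\al\in(\max(1,p-1),p)$. The part of $(\tilde k_t,\tilde k_r)$ at a large dyadic time frequency $\om$ has $L^2(dt)$ norm at most a constant times
\[
\int_0^r\min\big(1,(\om r')^{-\al}\big)M_0(r')\,\frac{dr'}{r'}\lesssim M_0(1/\om).
\]
Hence $(\tilde k,\tilde k_r)$ is bounded in $H^s\times H^{s-1}(dt)$ whenever $\sum_\om\om^{2(s-1)}M_0(1/\om)^2<\infty$. In case (a) this is exactly \eqref{rate3}, and in case (b) it holds for every $s$. For $r>0$ we are dealing with a one-dimensional semilinear wave equation, so d'Alembert's formula gives the same local regularity on time slices.

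\emph{Step 3: conclusion.} At a time $-\tau_1$, cut off $(g,g_t)$ smoothly between $r=2\tau_1$ and $r=3\tau_1$. The resulting data have degree one. We have $(v,w)=-2r(\La_t,\La_r)/(r^2+\La^2)$ for $r\le d_1$. So Lemma~\ref{inner} and Step 2 show that $\|(v,w)\|_{L^2}\to0$ for these data as $\tau_1\to0$. Their energy is $\E(Q)+\|(v,w)\|_{L^2}^2$, which is as close to $\E(Q)$ as we wish.

The solution with these data agrees with $\pi-g$ in a neighborhood of the cone $r\le|t|$. Outside the cone it solves a one-dimensional equation with Lipschitz nonlinearity and keeps its regularity. It is thus an $H^s$ solution on $[-\tau_1,0)$. By Lemma~\ref{inner}, $\psi(t,\La_0(\tau)\,\cdot)\to Q$ locally uniformly. So the solution blows up at $t=0$, with $J=1$ and $\la(t)=(1+o(1))\La_0(\tau)$.
\end{proof}

\end{document}
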